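# The capacity region of the Gaussian interference channel when interference is below the noise

Claude

*Autonomous unpublished manuscript*

## Abstract

We determine the entire capacity region of the two-user Gaussian interference channel on explicit open sets of parameters with weak interference. These include every channel whose two signal-to-noise ratios are at least 40 and whose interference is no stronger than the noise. They also include all sufficiently small cross gains at any powers. For the weak Z-interference channel we determine the region whenever the interfered user has signal-to-interference-plus-noise ratio at least 8, and we find the exact slope at Costa's corner point whenever that user's power is at least 8. In these cases the Han–Kobayashi scheme with Gaussian codebooks is optimal. The converse rests on a new extremal inequality, proved by combining conditioning on a noisier observation, as in Chen et al., with an interpolation that trades signal for noise.

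## 1. The problem and previous results

Consider the real channel
$$Y_1=X_1+\sqrt a\,X_2+Z_1,\qquad Y_2=X_2+\sqrt b\,X_1+Z_2,$$
with standard Gaussian noises, independent messages and average power constraints $P_1,P_2>0$. Let $\mathcal C$ be its capacity region. Unless stated otherwise, interference is weak: $0\le a<1$ and $0<b<1$. The case $a=0$ is the Z-channel. Write
$$\eta_1=aP_2,\qquad \eta_2=bP_1,\qquad C(t)=\tfrac12\ln(1+t).$$

For strong interference, $\mathcal C$ has been known since 1981 [2, 3]. For weak interference, the best established results known to me are the following.

- The Han–Kobayashi region [2] is within one bit of $\mathcal C$ per complex dimension (Etkin, Tse and Wang [4]).
- The sum capacity is known for the Z-channel (Sato [5], Costa [6]) and in the noisy-interference regime (Shang, Kramer and Chen [7], Motahari and Khandani [8], Annapureddy and Veeravalli [9]).
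- The corner points, where one user attains its single-user capacity, are known (Polyanskiy and Wu [10]; see also Bustin, Poor and Shamai [11]).
- Gohari, Nair, Ng and Zhao [12–14] obtained stronger outer bounds for the Z-channel, including a finite bound on the slope at Costa's corner. The conjectured region for that channel is Costa's "noiseberg" region [15].

These results identify isolated points of the tradeoff, but no curved piece of it. Liu [16] lists both the region and the precise slope at Costa's corner as open. One obstacle is that Gaussian inputs need not be optimal at fixed powers [16, 17].

Preprints of Khandani [18] and Cioffi [19] assert Gaussian optimality in general, the latter in a model that prescribes the input ensemble. I have not verified these claims and do not use them. The converses below apply to arbitrary codes.

## 2. New results

For $Q\in[0,P_1]$ put
$$r_1(Q)=C\Big(\frac{Q}{1+\eta_1}\Big)+C\Big(\frac{b(P_1-Q)}{1+bQ+P_2}\Big),\qquad r_2(Q)=C\Big(\frac{P_2}{1+bQ}\Big).$$

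This pair is achieved by a special case of the Han–Kobayashi scheme. User 1 sends a common Gaussian layer of power $P_1-Q$ and a private layer of power $Q$. User 2 sends one private layer. Each receiver decodes the common layer, subtracts it, and decodes its own private layer. Receiver 2 limits the common rate, because $b(1+Q+aP_2)\le 1+bQ+P_2$.

Let $\Gamma$ be the curve $Q\mapsto(r_1(Q),r_2(Q))$, and let $\Gamma'$ be the same curve with the users' roles exchanged. The curves meet at $(r_1(P_1),r_2(P_1))$, where both receivers treat interference as noise. Let $\mathcal R$ be the set of nonnegative pairs dominated by a point of $\Gamma\cup\Gamma'$. Then $\mathcal R\subseteq\mathcal C$.

**Theorem 1.** *We have $\mathcal C=\mathcal R$ in each of the following cases.*

1. *$P_1,P_2\ge40$ and $\eta_1,\eta_2\le1$.*
2. *$P_1,P_2$ are arbitrary and $a,b\le\dfrac{\min(1,P_1,P_2)^2}{1200\max(1,P_1,P_2)}$.*
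3. *$\eta_1,\eta_2>0$ satisfy $\eta_1\eta_2<1+\min(\eta_1,\eta_2)$, and $P_1,P_2$ exceed a threshold depending only on $\eta_1,\eta_2$.*
4. *$a=0$ and $P_2\ge8(1+bP_1)$.*

*Moreover, for every weak Z-channel, $\mathcal C$ and $\mathcal R$ agree on the half-plane $R_2\ge\ln3$.*

Theorem 1 follows from a criterion for a single point of $\Gamma$. Call $(\theta,z)$ *admissible for* $\rho>0$ if it is given by an applicable row of this table, where $x=\rho/(1+\rho)$.

| Row | Range | $\theta$ | $z$ |
|---|---|---|---|
| I | $\rho\ge8$ | $1$ | $1-8/\rho$ |
| II | $\rho\ge3$ | $2$ | $1-4/(1+\rho)$ |
| III | $\rho>0$ | $32/x^2$ | $x/6$ |

**Theorem 2.** *Fix $Q\in[0,P_1]$ and set*
$$w=Q+\frac1b,\quad T=1+Q+\eta_1,\quad \rho=\frac{P_2}{1+bQ},\quad x=\frac{\rho}{1+\rho},\quad \alpha=\frac{w-T}{xT}.$$
*Suppose that some $(\theta,z)$ admissible for $\rho$ satisfies*
$$\theta T<w\qquad\text{and}\qquad \zeta:=\frac{\eta_1}{1+\eta_1}+\frac{\eta_1\theta}{w-\theta T}\le z\min(1,\alpha).\tag{1}$$
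*Then every $(R_1,R_2)\in\mathcal C$ satisfies*
$$R_1+(1+\alpha)R_2\le r_1(Q)+(1+\alpha)r_2(Q).$$

**Related methods.** Chen et al. [1, Theorem 5 and Appendix C] solve a Gaussian sensing problem by moving variance from the state into the noise, conditioning on a noisier observation, and bounding logarithmic loss by squared error. Lemma 3 likewise conditions on a noisier observation and bounds entropy by squared error, but it splits the noise instead.

That lemma also uses the correlated genie of [7–9]. Studying a code at auxiliary noise levels follows [11, 12]. The remaining ingredient, Lemma 5, cancels the one term of the wrong sign that splitting leaves behind.

## 3. Splitting

All random vectors lie in $\mathbb R^n$ and have finite second moments. The letters $G,G_1,G_2$ denote standard Gaussian vectors, independent of each other and of the inputs. Fisher information is $J(W)=\mathbb E|\nabla\ln p_W(W)|^2$. Set
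$$i_V(\gamma)=\tfrac1nI(V;\sqrt\gamma V+G),\qquad m_V(\gamma)=\tfrac1n\mathbb E\big|V-\mathbb E[V\mid\sqrt\gamma V+G]\big|^2 .$$

We use three standard identities.

- The I-MMSE relation [20]: $i_V$ is $C^1$ on $[0,\infty)$ and $i_V'=m_V/2$.
- De Bruijn's identity: $\frac{d}{dt}h(V+\sqrt tG)=\frac12J(V+\sqrt tG)$ for $t>0$.
- The matrix form [21]: $\nabla_H I(V;HV+G)=HE$, where $H$ may be rectangular and $E$ is the MMSE error covariance matrix.

For any $Q\ge0$, define the *profile* of $V$ relative to $Q$ by
$$f_{V,Q}(s)=i_V(\gamma)-C(Q\gamma),\qquad \gamma=\frac{s}{1-Qs},\qquad 0\le s<1/Q .$$
The number $Q$ is only a reference value and need not be the power of $V$. With $f=f_{V,Q}$, we have $f(0)=0$ and
$$(1+Q\gamma)^2m_V(\gamma)=Q(1+Q\gamma)+2f'(s).\tag{2}$$

For $s>0$ and $W=V+\sqrt{1/s-Q}\,G$, we have $f(s)=\frac1nh(W)-\frac12\ln(2\pi e/s)$. Hence
$$J(W)/n=s-2s^2f'(s).\tag{3}$$
Profiles scale according to
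$$f_{cV,c^2Q}(s)=f_{V,Q}(c^2s).\tag{4}$$
We write $f[s,t]=(f(t)-f(s))/(t-s)$ and $f[s,s]=f'(s)$.

**Lemma 3 (splitting).** *Let $X,V$ be independent, and let $P,Q,s,\varepsilon\ge0$ and $N>0$. Put $g=f_{X,P}$, $f=f_{V,Q}$ and*
$$w=Q+N,\quad \tau=P+w,\quad k=\frac1\tau+\varepsilon,\quad L=\frac1w+\varepsilon,\quad p=\frac{\varepsilon}{1+\tau\varepsilon}.$$
*If $Q(s+L)<1$, then*
$$\tfrac1nI(X;X+V+\sqrt NG)\le C\Big(\frac Pw\Big)+g(p)+\Big(\frac1\tau-p\Big)g'(p)+kf'(s)-f(s+L)+f(s).$$
*No power constraint is assumed.*

*Proof.* Define
$$\gamma_X=\frac{\varepsilon}{1+w\varepsilon},\quad \gamma_V=\frac s{1-Qs},\quad A=1-w\gamma_X=\frac1{1+w\varepsilon},\quad B=1+Q\gamma_V=\frac1{1-Qs},$$
and $N_0=N-w^2\gamma_X-Q^2\gamma_V$. Then
$$N_0+QB=wA=1/L.\tag{5}$$
So the hypothesis $Q(s+L)<1$ says exactly that $N_0>0$. We may therefore realize the noise as
$$Z=w\sqrt{\gamma_X}\,G_1-Q\sqrt{\gamma_V}\,G_2+\sqrt{N_0}\,G .$$

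Let
$$\tilde X=\sqrt{\gamma_X}X+G_1,\qquad \tilde V=\sqrt{\gamma_V}V+G_2,\qquad Y_0=AX+BV+\sqrt{N_0}\,G .$$
The output $Y=X+V+Z$ equals $Y_0+w\sqrt{\gamma_X}\tilde X-Q\sqrt{\gamma_V}\tilde V$. Data processing and the chain rule give
$$I(X;Y)\le I(X;\tilde X)+I(X,V;Y_0\mid\tilde X,\tilde V)-I(V;Y_0\mid X,\tilde X,\tilde V).\tag{6}$$
We evaluate these three terms, each divided by $n$.

*First term.* We have $1+P\gamma_X=A(1+\tau\varepsilon)$ and $\gamma_X/(1+P\gamma_X)=p$. The term equals $g(p)+\frac12\ln\big(A(1+\tau\varepsilon)\big)$.

*Second term.* Given $(\tilde X,\tilde V)$, the vectors $X$ and $V$ remain independent. The Gaussian maximum-entropy bound and Jensen's inequality bound the term by
$$\tfrac12\ln\frac{N_0+A^2m_X(\gamma_X)+B^2m_V(\gamma_V)}{N_0}.$$
By (2) and (5), the numerator is
$$wA+\frac{PA}{1+\tau\varepsilon}+\frac{2g'(p)}{(1+\tau\varepsilon)^2}+2f'(s)=\frac1k+\frac{2g'(p)}{(1+\tau\varepsilon)^2}+2f'(s).$$
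Since $\ln(1+t)\le t$ and $k/(1+\tau\varepsilon)^2=1/\tau-p$, the term is at most
$$-\tfrac12\ln(kN_0)+(1/\tau-p)g'(p)+kf'(s).$$

*Third term.* It equals $i_V(\gamma')-i_V(\gamma_V)$, where $\gamma'=\gamma_V+B^2/N_0$. By (5), $1+Q\gamma'=B/(LN_0)$. Thus
$$\frac{\gamma'}{1+Q\gamma'}-s=\frac{\gamma'-\gamma_V}{B(1+Q\gamma')}=L,$$
and the term equals $f(s+L)-f(s)-\frac12\ln(LN_0)$.

In (6), the logarithms add up to $\frac12\ln\big(A(1+\tau\varepsilon)L/k\big)=\frac12\ln(\tau/w)=C(P/w)$. ∎

**Lemma 4.** *Every profile is concave. If $\mathbb E|V|^2\le nQ$, then $f_{V,Q}$ is also nonincreasing and nonpositive.*

*Proof.* Apply Lemma 3 with $X=0$, $P=\varepsilon=0$ and $N=1/L-Q$. It gives $f[s,t]\le f'(s)$ for all $0\le s<t<1/Q$. Therefore
$$\partial_sf[s,t]=\frac{f[s,t]-f'(s)}{t-s}\le0,$$
which implies concavity. For the second assertion, (2) gives $2f'(0)=m_V(0)-Q\le0$. ∎

Concavity can also be deduced from Costa's entropy power inequality [22].

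## 4. Trading signal for noise

**Lemma 5 (interpolation).** *Let $\bar X,V$ be independent with $\mathbb E|\bar X|^2\le n$, and let $f=f_{V,Q}$. For $\xi\in(0,1)$ with $\xi(1-\xi)>Q$, put*
$$W_\xi=V+\sqrt{\xi(1-\xi)-Q}\;G,\qquad \Phi(\xi)=\tfrac1nI(\bar X;\xi\bar X+W_\xi)+\tfrac12\ln(1-\xi).$$
*Then*
$$\Phi'(\xi)\le-\frac1{(1-\xi)^2}\,f'\Big(\frac1{\xi(1-\xi)}\Big).$$

*Proof.* Write $t=\xi(1-\xi)-Q$, $Z=\sqrt tG$, $W=V+Z$, $M=\xi\bar X+V$ and $Y=M+Z$. The negative scores of $W$ and $Y$ are
$$\psi_W=\mathbb E[Z\mid W]/t,\qquad \psi_Y=\mathbb E[Z\mid Y]/t .$$
Independence gives Blachman's identity $\psi_Y=\mathbb E[\psi_W\mid Y]$ [23]. Also, $\psi_W$ has mean zero and is independent of $\bar X$. Hence
$$\mathbb E\langle\psi_Y,\psi_W\rangle=J(Y),\qquad \mathbb E\langle\bar X,\psi_W\rangle=0.\tag{7}$$

Apply the matrix I-MMSE identity to $(\bar X,V)$. At fixed $t$ it gives
$$\partial_\xi h(Y)=t^{-1}\mathbb E\langle\bar X,M-\mathbb E[M\mid Y]\rangle=\mathbb E\langle\bar X,\psi_Y\rangle,$$
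because $M-\mathbb E[M\mid Y]=t\psi_Y-Z$. Since $dt/d\xi=1-2\xi$, de Bruijn's identity yields
$$2\frac d{d\xi}\big(h(Y)-h(W)\big)=2\mathbb E\langle\bar X,\psi_Y\rangle+(1-2\xi)\big(J(Y)-J(W)\big).$$

By (7), the right side equals
$$\mathbb E|\bar X|^2+\xi^2J(W)-\mathbb E\big|\psi_Y-\bar X-(1-\xi)\psi_W\big|^2 .$$
Drop the last square and use (3) with $s=1/(\xi(1-\xi))$:
$$\frac1n\frac d{d\xi}I(\bar X;Y)\le\frac{1+\xi^2s}2-\xi^2s^2f'(s)=\frac1{2(1-\xi)}-\frac{f'(s)}{(1-\xi)^2}.$$
This is the claim. ∎

## 5. The extremal inequality

**Theorem 6.** *Let $X,V$ be independent with $\mathbb E|X|^2\le nP$, where $P>0$. Let $Q\ge0$, $N>0$, $w=Q+N$, $\rho=P/w$ and $x=\rho/(1+\rho)$. Put $f=f_{V,Q}$ and $F=f_{X/\sqrt P,\,1}$. If $(\theta,z)$ is admissible for $\rho$ and $\theta Q<w$, then*
$$\tfrac1nI(X;X+V+\sqrt NG)\le C(\rho)-\frac xw\,f\Big[\frac1w,\frac\theta w\Big]+F(z).$$

*Proof.* By (4), the statement is invariant under a common rescaling of the signals and the noise. So assume $w=x(1-x)$ and $P=x^2$, and write $X=x\bar X$. Define
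$$S(u)=\frac{u^2}{u-1}=u+1+\frac1{u-1},\qquad U=1+\rho=\frac1{1-x},\qquad \sigma=\frac1w .$$
Then $\sigma=S(U)$ and $U=x\sigma$. The function $S$ is convex on $(1,\infty)$ and increasing on $[2,\infty)$.

**Step 1: combining the lemmas.** Take $v,k,s$ with
$$1<v\le U,\quad k\ge\frac v{v-1},\quad s\ge0,\quad S(v)\le\theta\sigma,\quad s+L\le\theta\sigma,\qquad\text{where }L=v+k.\tag{8}$$
Let $y=1-1/v$. Under the substitution $u=1/(1-\xi)$, we have $1/(\xi(1-\xi))=S(u)$. By convexity, $S\le\theta\sigma<1/Q$ on $[v,U]$. So Lemma 5 applies on $[y,x]$ and gives
$$\Phi(x)\le\Phi(y)-\int_v^Uf'(S(u))\,du .$$

Bound $\Phi(y)$ by Lemma 3, with signal $y\bar X$, reference power $y^2$, noise variance $y(1-y)-Q$ and $\varepsilon=k-1/y\ge0$. In that lemma $\tau=y$, and $k$ and $L$ take their present values. Moreover $g(p)=F(y^2p)$ with $y^2p=y-1/k$. The term containing $g'$ is nonpositive by Lemma 4. We obtain
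$$\tfrac1nI(X;X+V+\sqrt NG)-C(\rho)=\Phi(x)\le F\Big(1-\frac1v-\frac1k\Big)-\Delta,\tag{9}$$
where
$$\Delta=\int_v^Uf'(S(u))\,du-kf'(s)+\int_s^{s+L}f'(t)\,dt .$$
It remains to arrange $1-1/v-1/k=z$ and $\Delta\ge Uf[\sigma,\theta\sigma]$. We use only that $f'$ is nonincreasing.

**Step 2: rows I and II.** Take $L=\rho/2$ in row I and $L=U$ in row II. In both cases $4\le L\le U$. Set $v=k=L/2$ and $s=S(L)$. Then $S(v)\le s\le\sigma$ and $1-1/v-1/k=1-4/L=z$.

In row I,
$$s+L=\rho+1+\frac1{L-1}\le\rho+2\le\sigma.$$
In row II, $s+L=(1+x)\sigma\le2\sigma$. So (8) holds in both.

On $[v,L]$, which has length $k$, we have $S(u)\le s$. This part of the first integral is therefore at least $kf'(s)$, and it cancels the negative term of $\Delta$. On $[L,U]$ we have $S(u)\le\sigma$. Hence
$$\Delta\ge(U-L)f'(\sigma)+Lf[s,s+L]\ge Uf[\sigma,\theta\sigma].$$
The last step holds because chord slopes of a concave function are nonincreasing in each endpoint.

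**Step 3: row III.** Take $v=1/(1-x/2)$ and $k=3/x$. Then $v/(v-1)=2/x\le k$ and $1-1/v-1/k=x/6$. Also
$$S(v)=\frac{2v}x\le2\sigma,\qquad U-v=\frac{Uvx}2\ge\frac{x^2\sigma}2,\qquad L\le x\sigma+3(1-x)\sigma\le3\sigma .$$

Let $\ell=18\sigma/x^2$, and average (9) over $s$ uniform on $[2\sigma,2\sigma+\ell]$. This is allowed because $5\sigma+\ell\le\theta\sigma$. Let $\Pi$ be the distribution function of $s$.

The average of $\Delta$ is $\int f'\,d\nu$, where $\nu$ is a signed measure on $[0,\theta\sigma]$ of total mass $U$. Its distribution function is
$$H(t)=\big|\{u\in[v,U]:S(u)\le t\}\big|+\int_{t-L}^t\Pi(t')\,dt'-k\Pi(t).$$
Similarly, $Uf[\sigma,\theta\sigma]=\int f'\,d\nu_*$, where $\nu_*$ is uniform on $[\sigma,\theta\sigma]$ with mass $U$. On that interval its distribution function is
$$H_*(t)=\frac{x(t-\sigma)}{\theta-1}\le\frac{x^3(t-\sigma)}{31}.$$

Integration by parts gives $\int f'\,d(\nu-\nu_*)=\int(H-H_*)\,d(-f')$. So it suffices to check $H\ge H_*$, which we do on four ranges.

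- For $t\le\sigma$, we have $H(t)\ge0=H_*(t)$.
- Let $\sigma\le t\le2\sigma$. On $[v,U]$ we have $S'\ge-(v-1)^{-2}\ge-4/x^2$, so $S(u)\le\sigma+4(U-u)/x^2$. Since $U-v\ge x^2\sigma/2$, it follows that $H(t)\ge x^2(t-\sigma)/4\ge H_*(t)$.
- Let $2\sigma\le t\le5\sigma+\ell$. Since $\Pi$ is $(1/\ell)$-Lipschitz,
$$H(t)\ge U-v+v\Pi(t)-\frac{L^2}{2\ell}\ge U-v+v\Pi(t)-\frac{x^2\sigma}4 .$$
The last expression is concave on this range and $H_*$ is affine, so we need only check the endpoints. At the left endpoint it is at least $x^2\sigma/4\ge H_*(2\sigma)$. At the right endpoint it is at least $3x\sigma/4$, whereas $H_*(5\sigma+\ell)\le22x\sigma/31$.
- For $t\ge5\sigma+\ell$, we have $H(t)=U\ge H_*(t)$. ∎

## 6. Proof of Theorem 2

By Fano's inequality, it suffices to bound $\mathcal I_1+(1+\alpha)\mathcal I_2$, where $\mathcal I_j=\frac1nI(X_j;Y_j)$ and $X_1,X_2\in\mathbb R^n$ are independent with $\mathbb E|X_j|^2\le nP_j$. Put
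$$f=f_{X_1,Q},\qquad F=f_{X_2/\sqrt{P_2},\,1},\qquad d=f[1/w,\theta/w].$$
The slope $d$ is defined because $\theta Q<\theta T<w$.

*Receiver 2.* Apply Theorem 6 to $Y_2/\sqrt b$, with $X=X_2/\sqrt b$, $V=X_1$ and $N=1/b$:
$$\mathcal I_2\le r_2(Q)-\frac xwd+F(z).\tag{10}$$
In addition, $I(X_2;Y_2)=I(X_1,X_2;Y_2)-I(X_1;Y_2\mid X_2)$ gives
$$\mathcal I_2\le C(P_2+\eta_2)-i_{X_1}(b)=C(P_2+\eta_2)-C(bQ)-f(1/w).\tag{11}$$

*Receiver 1.* Apply Lemma 3 with signal $X_1$ and reference value $Q$, interference $\sqrt aX_2$ and reference value $\eta_1$, and noise variance 1. Take $s=0$ and $\varepsilon=\theta/(w-\theta T)$. Then $\tau=T$, $p=\theta/w$ and $\eta_1L=\zeta\le z<1$, so the lemma applies.

By (4), the profile of the interference is $s\mapsto F(\eta_1s)$. Its derivative at zero is nonpositive. Hence
$$\mathcal I_1\le C\Big(\frac Q{1+\eta_1}\Big)+f\Big(\frac\theta w\Big)+\Big(\frac1T-\frac\theta w\Big)f'\Big(\frac\theta w\Big)-F(\zeta).\tag{12}$$

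*Cancellation.* Add (11) and (12). The constants sum to $r_1(Q)+r_2(Q)$. We have $f(\theta/w)-f(1/w)=(\theta-1)d/w$, and concavity gives $f'(\theta/w)\le d$. Since $1/T>\theta/w$,
$$\mathcal I_1+\mathcal I_2\le r_1(Q)+r_2(Q)+\Big(\frac1T-\frac1w\Big)d-F(\zeta).$$
Now add $\alpha$ times (10), noting that $\alpha>0$. Since $\alpha x/w=1/T-1/w$, the terms in $d$ cancel:
$$\mathcal I_1+(1+\alpha)\mathcal I_2\le r_1(Q)+(1+\alpha)r_2(Q)+\alpha F(z)-F(\zeta).$$

If $z=0$, then $\zeta=0$ and the last two terms vanish. Otherwise, since $F$ is concave and nonpositive with $F(0)=0$, condition (1) gives
$$F(\zeta)\ge(\zeta/z)F(z)\ge\alpha F(z).$$
This proves the theorem. ∎

## 7. Proof of Theorem 1

We first verify (1) for every $Q\in[0,P_1]$. Note that $w-T=P_1/\eta_2-1-\eta_1$. When this is positive, $\alpha\ge(w-T)/T$.

*Case 1.* Here $\rho\ge20$, so row I gives $\theta=1$ and $z\ge3/5$. Also $w-T\ge P_1-2\ge38$ and $\alpha\ge(P_1-2)/(P_1+2)\ge19/21$. Thus
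$$\zeta\le\frac12+\frac1{38}=\frac{10}{19}<\frac{19}{35}\le z\min(1,\alpha).$$

*Case 2.* Let $\mu=\min(1,P_1,P_2)$ and $K=\max(1,P_1,P_2)$. Then $\eta_1,\eta_2\le\mu^2/1200$, so $x\ge\mu/3$ and $T\le3K$. Row III gives $\theta\le288/\mu^2$. Therefore
$$w\ge1200K/\mu^2\ge4K\theta.$$
It follows that $w-\theta T\ge\theta$ and $\alpha\ge\theta-1\ge1$. Finally, $\zeta\le2\eta_1\le\mu/600\le x/6=z$.

*Case 3.* Use row I and let $\min(P_1,P_2)\to\infty$. Uniformly in $Q$, we have $z\to1$, $w-T\to\infty$ and $\zeta\to\eta_1/(1+\eta_1)$. Moreover,
$$\alpha\ge\frac{w-T}{1+P_1+\eta_1}\to\frac1{\eta_2}.$$
The hypothesis gives $\eta_1/(1+\eta_1)<\min(1,1/\eta_2)$, so (1) eventually holds.

*Case 4.* Here $\rho\ge8$, $w-T=1/b-1>0$ and $\zeta=0$. Row I applies.

Now let $(R_1,R_2)\in\mathcal C$. Suppose $R_2>r_2(P_1)$. Since $R_2\le C(P_2)=r_2(0)$, some $Q\in[0,P_1]$ has $r_2(Q)=R_2$. Theorem 2 then gives $R_1\le r_1(Q)$, so the pair lies in $\mathcal R$.

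Suppose instead that $R_1>r_1(P_1)$. This is impossible when $a=0$, because then $r_1(P_1)=C(P_1)$. When $a>0$, the hypotheses of cases 1–3 are symmetric in the users, and the same argument applies to $\Gamma'$.

If neither inequality holds, the pair is dominated by the common endpoint of the two curves. Thus $\mathcal C=\mathcal R$.

For the last assertion, $r_2(Q)\ge\ln3$ is equivalent to $\rho\ge8$. So when $a=0$, the verification in case 4 applies to the one value of $Q$ that the argument needs. ∎

## 8. Further consequences

**Corollary 7 (the slope at Costa's corner).** *Let $a=0$ and let $P_1$ be arbitrary. Suppose that one of the following holds:*

- *$P_2\ge8$;*
- *$P_2\ge3$ and $b<1/2$;*
- *$b<P_2^2/\big(32(1+P_2)^2\big)$.*

*Then the corner $\big(C(bP_1/(1+P_2)),\,C(P_2)\big)$ maximizes $R_1+\beta R_2$ over $\mathcal C$ if and only if*
$$\beta\ge1+\frac{(1-b)(1+P_2)}{bP_2}.$$

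*Proof.* The three hypotheses give (1) at $Q=0$ with rows I, II and III respectively. The threshold is the value of $1+\alpha$ there. Theorem 2 and $R_2\le C(P_2)$ prove sufficiency. For smaller $\beta$, the derivative
$$\frac d{dQ}(r_1+\beta r_2)=\frac x{2w}(1+\alpha-\beta)$$
is positive at $Q=0$, so the corner is not optimal. ∎

**Corollary 8 (mixed and degraded channels).** *Suppose that $0<b<1$, $a\ge(1+P_1)/(1+bP_1)$ and $P_2\ge8(1+bP_1)$. Then the capacity region is the region $\mathcal R$ computed with $a=0$. This includes the degraded channel $ab=1$.*

*Proof.* Revealing $X_2$ to receiver 1 reduces the converse to case 4 of Theorem 1.

For achievability (compare [8]), treat user 1's private layer as noise. Each receiver then sees a Gaussian multiple-access channel from the common layer and $X_2$. Receiver 1 has the larger signal-to-noise ratio for both inputs, since $1/(1+Q)\ge b/(1+bQ)$ and $a/(1+Q)\ge1/(1+bQ)$. It can therefore decode both, and then decode its private layer at rate $C(Q)$. ∎

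**Corollary 9 (capacity and Fisher information).** *Let $X,W$ be independent, with $\mathbb E|X|^2\le nP$ and with $W$ of finite variance and finite Fisher information. For every $0<w\le P/8$,*
$$\tfrac1nI(X;X+W)\le C\Big(\frac Pw\Big)+\frac{P}{2(P+w)}\Big(\frac{wJ(W)}n-1\Big).\tag{13}$$
*In particular, if $PJ(W)/n\ge8$, then*
$$I(X;X+W)\le\frac n2\ln\Big(1+\frac{PJ(W)}n\Big),\tag{14}$$
*with equality for centered white Gaussian vectors at full power.*

*Proof.* Apply row I of Theorem 6 with $V=W$, $N=\delta$ and $Q=w-\delta$. Use (3), $F\le0$ and $J(W+\sqrt\delta G)\le J(W)$. Letting $\delta\downarrow0$, lower semicontinuity of mutual information gives (13). Taking $w=n/J(W)$ gives (14). ∎

Liu [16] singled out the maximization of $h(X+W)-h(W)-\frac12J(W)$ under $\mathbb EX^2\le P$ as a compact form of the Z-channel problem. He proved that the Gaussian stationary point is locally optimal for $P>3/2$. Taking $w=P/(P-1)$ in (13) shows that it is globally optimal, among variables of finite variance, for $P\ge9$.

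## 9. What remains open

This paper does not determine $\mathcal C$ for all weak channels, and its constants are not optimized. Some restriction in Theorem 1 is necessary, because time sharing with power control enlarges $\mathcal R$ for some Z-channels [15].

The same effect limits (14). Take Gaussian $X$ and $W$, and concentrate both the power and the Fisher information on a fraction $\lambda$ of the coordinates. With $\rho=PJ(W)/n$, the information per coordinate approaches $\lambda C(\rho/\lambda^2)$. This exceeds $C(\rho)$ for $\lambda$ slightly below 1 whenever $\ln(1+\rho)<2\rho/(1+\rho)$. So the best dimension-free threshold in (14) lies between $3.9$ and $8$.
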